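\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\lieh}{\mathfrak h}
\newcommand{\liea}{\mathfrak a}
\newcommand{\dens}{\mathfrak m}
\newcommand{\cdim}{\dim_{\mathrm c}}
\newcommand{\cP}{\mathcal P}

\title[Combinatorial dimension and higher rank lattices]{Zimmer's bound for the combinatorial dimension of actions of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

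\begin{abstract}
A subset of a group has combinatorial dimension at most $d$ if any $k$ of its translates cut the group into $O(k^d)$ pieces. The positive cone of a left order has dimension one. We prove that in a lattice of $\SL(n,\R)$, $n\geq 3$, every subset of dimension less than $n-1$ is uniformly distributed, and is periodic outside a set of arbitrarily small density. The bound $n-1$ is sharp, and it is the bound of Zimmer's conjecture.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Zimmer's program predicts that a lattice $\Gamma$ in $\SL(n,\R)$, $n\geq3$, has no interesting action in dimension less than $n-1$, the dimension of the projective space. For smooth actions on closed manifolds, Brown, Rodriguez Hertz and Wang \cite{BRHW} showed that there is an invariant measure below this bound, and Brown, Fisher and Hurtado \cite{BFH} showed that the action is then finite. These proofs rely on derivatives.

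Without regularity, the model case is dimension one. Witte \cite{Witte} treated arithmetic groups of $\mathbb Q$-rank at least two. Ghys \cite{Ghys} and Burger--Monod \cite{BM} produced finite orbits on the circle. Deroin and Hurtado \cite{DH} completed the picture: an irreducible lattice in a semi-simple Lie group of rank at least two with finite center is not left-orderable. See \cite{WM} for an exposition and a $p$-adic version. Their proof recovers derivatives from a harmonic parametrization of the line, and it uses the order throughout. They raise the possibility that Zimmer's program holds for topological actions in all dimensions.

We show here that one counting property of the line is enough for this rigidity: $k$ intervals cut it into $O(k)$ pieces. In $\R^d$, $k$ hyperplanes give $O(k^d)$ pieces. Taking this exponent as the definition of dimension gives a notion which makes sense for any action on any set, and which involves no derivative, order or topology. We prove that Zimmer's bound $n-1$ is exactly the threshold of rigidity for this notion.

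\subsection{Statement of results}

\begin{definition}
Let $\Gamma$ act on a set $Y$ and let $\cP$ be a finite partition of $Y$. We denote by $p_\cP(k)$ the largest number of non-empty cells of $\gamma_1\cP\vee\dots\vee\gamma_k\cP$, where $\gamma_1,\dots,\gamma_k\in\Gamma$. The \emph{combinatorial dimension} of $\cP$ is
\[ \cdim\cP=\inf\{d : p_\cP(k)=O(k^d)\}. \]
For $A\subset\Gamma$, we write $p_A$ and $\cdim A$ for the partition $\{A,\Gamma\setminus A\}$ and the action by left translations.
\end{definition}

The function $p_\cP$ is the maximal pattern complexity of Kamae and Zamboni \cite{KZ}. In model theory its exponent is known as the (dual) Vapnik--Chervonenkis density, see \cite{ADHMS}.

In this article $G$ is a connected simple Lie group with finite center and real rank at least two, and $\Gamma\subset G$ is a lattice, uniform or not. We let $d(G)$ be the largest of $2$ and the numbers $h-1$, where $h$ runs over the Coxeter numbers of the split simple subalgebras of $\lieg$ of type $A$, $D$ or $E$. In particular
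\[ d(\SL(n,\R))=n-1 . \]

\begin{theorem}\label{t:uniform}
There is a family $(\mu_t)_{t\geq t_0}$ of finitely supported probability measures on $\Gamma$ with the following property. For every $A\subset\Gamma$ with $\cdim A<d(G)$, there are $\dens(A)\in[0,1]$ and $C,\eta>0$ such that
\[ |\mu_t(xAy)-\dens(A)|\leq Ce^{-\eta t}\quad\text{for all } x,y\in\Gamma \text{ and } t\geq t_0 . \]
\end{theorem}

So on sets of small dimension the measures $\mu_t$ behave like a two-sided F\o lner sequence, although $\Gamma$ has property $(T)$. We call $\dens(A)$ the \emph{density} of $A$. A subset of $\Gamma$ is \emph{periodic} if it is a union of cosets of a finite index subgroup. Up to small density, these are the only sets of small dimension.

\begin{theorem}\label{t:periodic}
Let $\Gamma$ be a lattice in $\SL(n,\R)$, $n\geq3$, and let $A\subset\Gamma$ satisfy $\cdim A<n-1$. Then for every $\varepsilon>0$ there is a periodic set $B$ with $\dens(A\triangle B)<\varepsilon$.
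\end{theorem}

The \emph{combinatorial dimension of an action} by homeomorphisms on a compact metric space $M$ is the infimum of the numbers $d$ such that $M$ has finite partitions $\cP$ of arbitrarily small mesh with $\cdim\cP\leq d$. Every action on the interval or the circle has dimension at most one. An action on a closed surface has dimension at most two if there are arbitrarily fine triangulations in each of which two translates of edges are equal or meet in a bounded number of points.

\begin{theorem}\label{t:actions}
Let $\Gamma$ act by homeomorphisms on a compact metric space $M$, with combinatorial dimension less than $d(G)$.
\begin{enumerate}
\item For every $\varphi\in C(M)$, the averages $\sum_\gamma\mu_t(\gamma)\,\varphi\circ\gamma$ converge uniformly. Every orbit closure carries exactly one invariant probability measure.
\item If $G=\SL(n,\R)$, the space $M$ is connected and some orbit is dense, then this measure is the Dirac mass at a global fixed point. In particular, if the action is minimal then $M$ is a point.
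\end{enumerate}
\end{theorem}

\begin{remark}\label{r:sharp}
For $G=\SL(n,\R)$, the bound $n-1$ is sharp in these three theorems. Partitions by hyperplanes show that the projective action on $\R P^{n-1}$ has combinatorial dimension at most $n-1$. This action is minimal and has no invariant measure. Let $\Delta$ be an open simplex in an affine chart, $v\in\R P^{n-1}$, and $A=\{\gamma:\gamma v\in\Delta\}$. Then $\cdim A\leq n-1$. The action is minimal and proximal, so every finite set of points can be moved into any non-empty open set. Hence every finite subset of $\Gamma$ is contained in one translate of $A$ and is disjoint from another. Thus $A$ is not uniformly distributed for any choice of $\mu_t$. It is not close to a periodic set $B$ either: the densities of $A$ in the cosets of a normal subgroup $\Gamma'$ of finite index cannot be translation invariant, as $\R P^{n-1}$ has no $\Gamma'$-invariant measure.
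\end{remark}

Recall that a partial order is \emph{directed} if every finite set has an upper bound and a lower bound.

\begin{corollary}\label{c:orders}
If $\Gamma$ is given a left-invariant directed partial order, then its positive cone $P$ satisfies $\cdim P\geq d(G)$.
\end{corollary}

For a total order the translates of $P$ are nested, so $p_P(k)\leq k+1$. Since $d(G)\geq2$, the theorem of Deroin and Hurtado for simple groups is the one-dimensional case of Corollary \ref{c:orders}. Our proof does not use their result.

The analytic estimate behind these statements also has a consequence for operator algebras.

\begin{corollary}\label{c:AP}
Let $2+\frac{2}{d(G)-1}<p<\infty$. Then $G$ does not have the property $\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}$ of \cite{LdlS}. Consequently, the non-commutative $L^p$-space of the von Neumann algebra of $\Gamma$ does not have the completely bounded approximation property.
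\end{corollary}

This was proved for $\SL(3,\R)$ and $p>4$ by Lafforgue and de la Salle \cite{LdlS}. De Laat and de la Salle \cite{dLdlS} reached the range $p>2+\frac2{n-2}$ for $\SL(2n-3,\R)$. Here it is reached for $\SL(n,\R)$.

\begin{remark}
We do not settle the topological Zimmer conjecture in dimension two or more. For an arbitrary action by homeomorphisms on a manifold of dimension at least two, nothing bounds the combinatorial dimension. What we show is that an action which violates the conclusions of Theorem \ref{t:actions} has at least the combinatorial complexity of the projective action. We also do not treat irreducible lattices in products, which are covered in dimension one by \cite{DH}.
\end{remark}

\subsection{Outline of the proof}

\subsubsection{From counting to singular values}
If $p_A(k)=O(k^d)$, the chaining argument of Dudley \cite{Dudley} shows that the kernel $1_A(\gamma\gamma')$ lies in the Schatten class $S_q$ as soon as $\frac1q<\frac12+\frac1{2d}$. The bound is uniform over all probability measures in the two variables. This property passes to the smooth function $f$ on $G$ obtained from $1_A$ by induction.

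\subsubsection{Regularity along the center of a Heisenberg group}
In the Heisenberg group of dimension $2m+1$, the central coordinate of a product is $s+t+\langle x,y\rangle$. Averaging an $S_q$ kernel over the level sets of this expression gives a H\"older function when $\frac1q>\frac12+\frac1{2(m+1)}$. The two conditions on $q$ are compatible exactly when $d<m+1$. In $\SL(n,\R)$, every root group is the center of a Heisenberg group with $m+1=n-1$.

\subsubsection{Propagating invariance}
We multiply on both sides by large diagonal elements which contract the two halves of the Heisenberg group. The H\"older estimate then says that $f$ varies very little along every simple coroot, far inside the Weyl chamber. So $f$ has a limit there. The same estimate shows that this limit is invariant under the simple reflections, and hence under $G$.

The idea of turning a H\"older estimate into displacements in the Weyl chamber is due to Lafforgue \cite{Lafforgue}, who also used Heisenberg groups in the non-archimedean case. Its version for Schatten norms is due to Lafforgue and de la Salle \cite{LdlS}. These works move in the chamber by means of functions which are bi-invariant under a compact group. We work instead with Lipschitz functions and regular elements, and we adapt the polarization of the Heisenberg group to each simple root. This is what gives the sharp exponent.

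\subsubsection{Organization of the article}
Section \ref{s:Lie} contains the Lie theory and Section \ref{s:Schatten} the two Schatten estimates. In Section \ref{s:invariance} we construct the invariant limit and prove Corollary \ref{c:AP}. Theorem \ref{t:uniform} and Corollary \ref{c:orders} are proved in Section \ref{s:lattice}, and Theorems \ref{t:periodic} and \ref{t:actions} in Section \ref{s:classification}.

\section{Review of Lie theory}\label{s:Lie}

\subsection{Notation}
The Lie algebra $\lieg$ contains a split simple subalgebra of rank at least two, see \cite[Ch.~I, \S1.6]{Margulis}. We fix one, denoted $\lieh$. If $d(G)>2$, we take $\lieh$ of type $A$, $D$ or $E$ with Coxeter number $d(G)+1$. We set
\[ m=d(G)-1\geq1 . \]

Let $H\subset G$ be the connected subgroup with Lie algebra $\lieh$. Fix a split Cartan subalgebra $\liea\subset\lieh$ and a system of simple roots. We write $\liea_r$ for the set of $a\in\liea$ on which all simple roots are at least $r$, and $\rho\in\liea$ for the element on which they all equal $1$.

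For a simple root $\alpha$, choose an $\mathfrak{sl}_2$-triple $(e_\alpha,h_\alpha,e_{-\alpha})$, and let $s_\alpha$ be the corresponding reflection. Put
\[ u_{\pm\alpha}(s)=\exp(se_{\pm\alpha}),\qquad w_\alpha=u_{-\alpha}(-1)\,u_\alpha(1)\,u_{-\alpha}(-1). \]
The element $w_\alpha$ acts on $\liea$ as $s_\alpha$. Conjugating its definition by $\exp(-\frac\ell2h_\alpha)$ gives, for every $\ell\in\R$,
\begin{equation}\label{e:bruhat}
u_\alpha(e^{-\ell})=u_{-\alpha}(e^{\ell})\,\exp(-\ell h_\alpha)\,w_\alpha\,u_{-\alpha}(e^{\ell}).
\end{equation}
Let $N_\alpha^+$ be the unipotent subgroup of $H$ corresponding to the positive roots other than $\alpha$. Let $N_\alpha^-$ correspond to the negative roots other than $-\alpha$. Both are normalized by $u_\alpha(\R)$.

\subsection{Heisenberg configurations}

\begin{lemma}\label{l:config}
For every simple root $\alpha$, there are continuous maps $X,Y:\R^m\to H$ such that
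\[ u_\alpha(s)X(x)\cdot Y(y)u_\alpha(t)=n^-\,u_\alpha\big(s+t+\langle x,y\rangle\big)\,n^+ , \]
where $n^\pm\in N_\alpha^\pm$ depend continuously on $(x,s,y,t)$.
\end{lemma}

\begin{proof}
Since $u_\alpha(\R)$ normalizes $N_\alpha^\pm$, we may assume $s=t=0$.

Suppose $m=1$. Choose a simple root $\beta$ adjacent to $\alpha$, and root vectors with $[e_{\alpha+\beta},e_{-\beta}]=e_\alpha$. Put $X(x)=\exp(xe_{\alpha+\beta})$ and $Y(y)=\exp(ye_{-\beta})\in N_\alpha^-$. As $\alpha-\beta$ is not a root,
\[ Y(y)^{-1}X(x)Y(y)=\exp(xe_{\alpha+\beta}+xy\,e_\alpha)\in u_\alpha(xy)N^+_\alpha . \]

Suppose now that $\lieh$ is of type $A$, $D$ or $E$, with Coxeter number $h=m+2$. There are $2h-4=2m$ roots $\gamma$ with $\gamma(h_\alpha)=1$, and they are paired by $\gamma\mapsto\alpha-\gamma$. Since $\alpha$ is simple, exactly one root in each pair is positive. Call the positive ones $\gamma_1,\dots,\gamma_m$.

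The only root taking a value at least $2$ on $h_\alpha$ is $\alpha$. So the $2m$ root spaces, together with $\R e_\alpha$, form a Heisenberg algebra. We can normalize the root vectors so that $[e_{\gamma_i},e_{\alpha-\gamma_j}]=\delta_{ij}e_\alpha$. Put
\[ X(x)=\exp\Big(\sum_i x_ie_{\gamma_i}\Big)\in N_\alpha^+,\qquad Y(y)=\exp\Big(\sum_i y_ie_{\alpha-\gamma_i}\Big)\in N_\alpha^- . \]
Then $X(x)Y(y)=Y(y)\,u_\alpha(\langle x,y\rangle)\,X(x)$.
\end{proof}

\subsection{Horospherical subgroups}
Let $U^+$ be the set of $g\in G$ with $e^{-t\rho}ge^{t\rho}\to1$ as $t\to+\infty$. Let $U^-$ be the set of $g\in G$ with $e^{t\rho}ge^{-t\rho}\to1$.

\begin{lemma}\label{l:generate}
A closed subgroup $S\subset G$ which contains all the $w_\alpha$ and one of $U^+$, $U^-$ is equal to $G$.
\end{lemma}

\begin{proof}
We treat the case of $U^+$; the other is symmetric. The group $S$ contains $u_\alpha(\R)$ and its conjugate $u_{-\alpha}(\R)$ for every simple $\alpha$. So it contains $H$.

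Every non-trivial irreducible $\lieh$-submodule of $\lieg$ contains an eigenvector of $\mathrm{ad}\,\rho$ with positive eigenvalue. It is therefore contained in the Lie algebra of $S$. The sum of these submodules is $[\lieh,\lieg]$. Now $\lieg$ is the direct sum of $[\lieh,\lieg]$ and the centralizer of $\lieh$, and this centralizer normalizes $[\lieh,\lieg]$. Hence $[\lieh,\lieg]$ generates a non-zero ideal, which is $\lieg$.
\end{proof}

\section{Some estimates on Schatten norms}\label{s:Schatten}

For a matrix or an integral kernel $K$, we denote by $\|K\|_q$ the $\ell^q$-norm of its singular values. Thus $\|K\|_2$ is the Hilbert--Schmidt norm and $\|K\|_\infty$ is the operator norm.

\subsection{Set systems}
The following lemma is Dudley's \cite{Dudley}. Haussler \cite{Haussler} gave a sharper form, which we do not need.

\begin{lemma}\label{l:packing}
Let $(I,\mu)$ be a probability space, let $1\leq d<d'$ and $0<\varepsilon\leq1$. Let $c_1,\dots,c_N\subset I$ satisfy $\mu(c_i\triangle c_j)>\varepsilon$ for $i\neq j$. Assume that for every $k\geq 1$, these sets have at most $C_0k^d$ distinct traces on almost every $k$-tuple of points. Then $N\leq C\varepsilon^{-d'}$, where $C$ depends only on $C_0,d,d'$.
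\end{lemma}

\begin{proof}
Assume $N\geq2$, and choose $k=\lceil2\varepsilon^{-1}\log N\rceil$ independent random points. The probability that two of the sets have the same trace is at most $\frac{N^2}2e^{-\varepsilon k}\leq\frac12$. Hence $N\leq C_0k^d\leq C_0(4\varepsilon^{-1}\log N)^d$. We conclude using $(\log N)^d=O(N^{1-d/d'})$.
\end{proof}

\begin{lemma}\label{l:chaining}
Let $(E_{ij})$ be a finite matrix with entries in $\{0,1\}$. Assume that its columns have at most $C_0k^d$ distinct restrictions to any $k$ rows, where $d\geq1$. Let $\frac12\leq\frac1q<\frac12+\frac1{2d}$. Then for all vectors $\xi,\zeta$,
\[ \big\|(\xi_iE_{ij}\zeta_j)_{ij}\big\|_q\leq C\|\xi\|_2\|\zeta\|_2 , \]
where $C$ depends only on $C_0,d,q$.
\end{lemma}

\begin{proof}
We may assume that $\xi,\zeta$ are unit vectors with non-zero entries. Choose $d'>d$ with $\frac1q<\frac12+\frac1{2d'}$. View the columns as subsets of the set of rows, with the measure $\mu(i)=|\xi_i|^2$.

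For $l\geq0$, take a maximal family of columns at mutual distance more than $2^{-l}$. Replace each column of $E$ by a nearest member of this family, and multiply the entries by $\xi_i\zeta_j$. Call the resulting matrix $K_l$, and put $K=(\xi_iE_{ij}\zeta_j)$. By Lemma \ref{l:packing},
\[ \operatorname{rank}K_l\leq C2^{ld'},\qquad \|K-K_l\|_2^2\leq2^{-l}. \]
Moreover $\|K_0\|_q\leq1$, and $K_l=K$ for large $l$.

A matrix $T$ of rank $R$ satisfies $\|T\|_q\leq R^{1/q-1/2}\|T\|_2$. Therefore
\[ \|K_{l+1}-K_l\|_q\leq C\,2^{\,l\left(d'(\frac1q-\frac12)-\frac12\right)} , \]
and this is summable in $l$.
\end{proof}

\subsection{Averages over hypersurfaces}
From now on, $q$ is an exponent such that
\begin{equation}\label{e:q}
\frac12+\frac1{2(m+1)}<\frac1q<1 .
\end{equation}
Let $Q=[0,1]^m$ and $J=[-m-2,1]$.

\begin{lemma}\label{l:holder}
There are $C$ and $\kappa\in(0,\frac12]$, depending only on $m$ and $q$, with the following property. Let $\Phi(x,s;y,t)$ be a continuous kernel on $(Q\times[0,1])\times(Q\times J)$. For $|\sigma|\leq1$, put
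\[ I(\sigma)=\int_{Q\times[0,1]\times Q}\Phi\big(x,s;\,y,\sigma-s-\langle x,y\rangle\big)\,dx\,ds\,dy . \]
Then $|I(\sigma)-I(\sigma')|\leq C\,\|\Phi\|_q\,|\sigma-\sigma'|^\kappa$.
\end{lemma}

\begin{proof}
Extend $I$ to $\R$ as the density of the image of $\Phi\,dx\,ds\,dy\,dt$ under the map $s+t+\langle x,y\rangle$. It is bounded and compactly supported, and it is continuous on $[-1,1]$.

Let $(\psi_j)_{j\geq0}$ be a Littlewood--Paley decomposition of the Dirac mass. So $\|\psi_j\|_{L^2}\leq C2^{j/2}$, the transforms $\widehat\psi_j$ are uniformly bounded, and for $j\geq1$ they are supported in $2^{j-1}\leq|\lambda|\leq2^{j+1}$. For $\sigma\in\R$ we have
\[ (I*\psi_j)(\sigma)=\iint\Phi\,T_j,\qquad T_j(x,s;y,t)=\psi_j\big(\sigma-s-t-\langle x,y\rangle\big). \]
Integrating first in $t$ gives $\|T_j\|_2\leq C2^{j/2}$.

To bound the operator norm for $j\geq1$, regard $T_j$ as a kernel on the whole of $\R^{m+1}\times\R^{m+1}$. The Fourier transform in the last variable decomposes it into the operators on $L^2(\R^m)$ with kernels $\widehat\psi_j(\lambda)e^{i\lambda(\sigma-\langle x,y\rangle)}$. By Plancherel's theorem, such an operator has norm $|\widehat\psi_j(\lambda)|(2\pi/|\lambda|)^{m/2}$. Hence $\|T_j\|_\infty\leq C2^{-jm/2}$. For $j=0$ the same bound follows from $\|T_0\|_\infty\leq\|T_0\|_2$.

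Let $p>2$ be the exponent conjugate to $q$. Then
\[ \|T_j\|_p\leq\|T_j\|_2^{2/p}\|T_j\|_\infty^{1-2/p}\leq C\,2^{-j\left(\frac m2-\frac{m+1}p\right)} . \]
The number $\frac m2-\frac{m+1}p$ is positive, by \eqref{e:q}. Let $\kappa$ be the minimum of this number and $\frac12$. H\"older's inequality for Schatten norms gives
\[ \sup|I*\psi_j|\leq C\|\Phi\|_q2^{-j\kappa}. \]
This is the Littlewood--Paley characterization of $\kappa$-H\"older functions.
\end{proof}

\section{Propagating invariance}\label{s:invariance}

We write $|g|$ for the distance from $g$ to the identity in a left-invariant Riemannian metric on $G$. The exponent $q$ still satisfies \eqref{e:q}.

\begin{definition}
A function $f:G\to\mathbb C$ is \emph{$B$-admissible} if:
\begin{enumerate}
\item $|f|\leq B$, and $|f(sgs')-f(g)|\leq B(|s|+|s'|)$ for all $s,g,s'\in G$;
\item $\|(\xi_if(g_ih_j)\zeta_j)_{ij}\|_q\leq B\|\xi\|_2\|\zeta\|_2$ for all finite families $(g_i)$, $(h_j)$ in $G$ and all vectors $\xi,\zeta$.
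\end{enumerate}
\end{definition}

If $f$ is $B$-admissible, then $g\mapsto f(xgy)$ is $CB$-admissible, where $C$ depends only on $x$ and $y$. The goal of this section is the following statement.

\begin{theorem}\label{t:limit}
There are $C,\eta>0$, depending only on $G$ and $q$, such that for every $B$-admissible function $f$ there is a number $L(f)$ with
\[ |f(e^{t\rho})-L(f)|\leq CBe^{-\eta t}\quad\text{for all }t\geq0 . \]
Moreover $L(f(x\,\cdot\,y))=L(f)$ for all $x,y\in G$.
\end{theorem}

\subsection{The fundamental lemma}

\begin{lemma}\label{l:fundamental}
Let $f$ be $B$-admissible and let $\alpha$ be a simple root. For $a,b\in\liea_r$ and $0\leq\ell\leq r$,
\[ \big|f(e^{a+b-\ell h_\alpha}w_\alpha)-f(e^{a+s_\alpha b})\big|\leq CB\,(e^{-\kappa\ell}+e^{\ell-r}). \]
\end{lemma}

\begin{proof}
Put $D=e^a$ and $D'=e^{s_\alpha b}$. With the notation of Lemma \ref{l:config}, consider the kernel
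\[ \Phi(x,s;y,t)=f\big(D\,u_\alpha(s)X(x)\cdot Y(y)u_\alpha(t)\,D'\big). \]
Approximating $\Phi$ by step kernels and using (2), we get $\|\Phi\|_q\leq CB$. With $\sigma=s+t+\langle x,y\rangle$, we have
\[ \Phi(x,s;y,t)=f\big((Dn^-D^{-1})\cdot Du_\alpha(\sigma)D'\cdot(D'^{-1}n^+D')\big), \]
where $n^\pm$ stay in a fixed compact subset of $N_\alpha^\pm$.

Conjugation by $D$ contracts $N_\alpha^-$ by a factor $e^{-r}$. The reflection $s_\alpha$ permutes the positive roots other than $\alpha$, so conjugation by $D'^{-1}$ contracts $N_\alpha^+$ by a factor $e^{-r}$. By (1), the function $I$ of Lemma \ref{l:holder} therefore satisfies
\[ |I(\sigma)-f(Du_\alpha(\sigma)D')|\leq CBe^{-r}. \]
Comparing $\sigma=e^{-\ell}$ with $\sigma=0$ gives
\begin{equation}\label{e:compare}
\big|f(Du_\alpha(e^{-\ell})D')-f(e^{a+s_\alpha b})\big|\leq CB(e^{-\kappa\ell}+e^{-r}).
\end{equation}
On the other hand, \eqref{e:bruhat} and the relation $w_\alpha D'=e^bw_\alpha$ give
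\[ Du_\alpha(e^{-\ell})D'=u_{-\alpha}(e^{\ell-\alpha(a)})\cdot e^{a+b-\ell h_\alpha}w_\alpha\cdot u_{-\alpha}(e^{\ell-\alpha(b)}). \]
The two outer factors are within $Ce^{\ell-r}$ of the identity. The lemma follows from (1) and \eqref{e:compare}.
\end{proof}

\subsection{Convergence in the Weyl chamber}

\begin{lemma}\label{l:slow}
There is $\eta>0$ such that $|f(e^{c})-f(e^{c'})|\leq CBe^{-\eta r}$ for every $B$-admissible $f$, whenever $r\geq0$, $c\in\liea_r$ and $\|c-c'\|\leq1$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. The simple coroots span $\liea$, so it is enough to treat $c'=c+vh_\alpha$ with $\alpha$ simple and $|v|\leq1$.

Put $\ell=r/8$ and $a=b=\frac12(c+\ell h_\alpha)$. Every simple root is at least $-3$ on $h_\alpha$, so $a\in\liea_{5r/16}$. Apply Lemma \ref{l:fundamental} to the function $f(\cdot\,w_\alpha^{-1})$, once with $\ell$ and once with $\ell-v$. The second term on its left-hand side is the same in both cases. The first terms are $f(e^c)$ and $f(e^{c'})$. This gives the estimate with $\eta=\kappa/8$.
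\end{proof}

Summing these estimates along the ray $\R_+\rho$ shows that $f(e^{t\rho})$ converges to a limit $L(f)$, at the rate stated in Theorem \ref{t:limit}.

Let $c$ be in the open Weyl chamber. For some $\varepsilon>0$, the segment from $tc$ to $t\rho$ lies in $\liea_{\varepsilon t}$. Its length is $O(t)$. Hence
\begin{equation}\label{e:anyray}
\lim_{t\to\infty}f(e^{tc})=L(f).
\end{equation}

\subsection{Invariance of the limit}
Let $S_{\mathrm l}$ be the set of $x\in G$ such that $L(f(x\,\cdot))=L(f)$ for all admissible $f$. Define $S_{\mathrm r}$ in the same way with right translations. These are subgroups of $G$, and they are closed by (1).

For $x\in U^+$ we have $f(xe^{t\rho})=f(e^{t\rho}\cdot e^{-t\rho}xe^{t\rho})$, and the last factor tends to the identity. So $U^+\subset S_{\mathrm l}$. Similarly $U^-\subset S_{\mathrm r}$.

Fix a simple root $\alpha$. Since $s_\alpha\rho=\rho-h_\alpha$, we have
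\[ 2\rho+s_\alpha\rho=3\rho-h_\alpha,\qquad \rho+2s_\alpha\rho=s_\alpha(3\rho-h_\alpha). \]
Both $3\rho-h_\alpha$ and $3\rho-\frac12h_\alpha$ lie in the open Weyl chamber. We apply Lemma \ref{l:fundamental} twice, with $r=t$ and $\ell=t/2$, and let $t\to\infty$ using \eqref{e:anyray}.

For $(a,b)=(2t\rho,t\rho)$ we obtain
\[ L(f(\cdot\,w_\alpha))=L(f). \]
For $(a,b)=(t\rho,2t\rho)$ we have $e^{a+s_\alpha b}=w_\alpha^{-1}e^{t(3\rho-h_\alpha)}w_\alpha$, and we obtain
\[ L(f(\cdot\,w_\alpha))=L(f(w_\alpha^{-1}\cdot w_\alpha)). \]
These identities hold for every admissible $f$. Hence $w_\alpha\in S_{\mathrm r}$ and $w_\alpha\in S_{\mathrm l}$. By Lemma \ref{l:generate}, $S_{\mathrm l}=S_{\mathrm r}=G$. This completes the proof of Theorem \ref{t:limit}.

\subsection{Proof of Corollary \ref{c:AP}}
Recall that $\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}$ asks for a net $(\varphi_i)$ in the Fourier algebra of $G$ with two properties. It converges to $1$ uniformly on compact sets, and the kernels $\varphi_i(g^{-1}h)$ are uniformly completely bounded Schur multipliers of $S_p$.

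Suppose that such a net exists. The exponent $q$ conjugate to $p$ satisfies \eqref{e:q}. By duality, these kernels are uniformly bounded multipliers of $S_q$, and so are their restrictions to finite sets, see \cite[Section 1]{LdlS}. Applying them to matrices of rank one gives condition (2).

Convolve $\varphi_i$ on both sides with a fixed smooth compactly supported probability density. The resulting functions $f_i$ are $B$-admissible for a common $B$, and they converge pointwise to $1$. Each of them vanishes at infinity, so $L(f_i)=0$. Theorem \ref{t:limit} gives $|f_i(e^{t\rho})|\leq CBe^{-\eta t}$ for all $i$, which is a contradiction for large $t$.

For the last assertion we use two results of \cite{LdlS}. The completely bounded approximation property of the $L^p$-space of $\Gamma$ implies $\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}$ for $\Gamma$. This property passes from a lattice to the ambient group. \qed

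\section{From the Lie group to the lattice}\label{s:lattice}

\subsection{The induced function}
Let $A\subset\Gamma$ satisfy $p_A(k)\leq C_0k^d$, with $1\leq d<d(G)=m+1$. Choose $q$ such that
\[ \frac12+\frac1{2(m+1)}<\frac1q<\frac12+\frac1{2d}. \]
For $\theta,\theta'\in C_c^\infty(G)$, define
\[ F^A_{\theta,\theta'}(g)=\sum_{\gamma\in A}\int_G\theta(\omega)\,\theta'(\gamma^{-1}\omega g)\,d\omega . \]
We also put $W(\theta)=\sup_{g\in G}\sum_{\lambda\in\Gamma}|\theta(\lambda g)|$. This number is finite even when $\Gamma$ is not uniform. Indeed, if $\theta$ is supported in a compact set $Z$, each sum has at most $|\Gamma\cap ZZ^{-1}|$ non-zero terms.

\begin{lemma}\label{l:induced}
The function $F^A_{\theta,\theta'}$ is $B$-admissible, where $B$ does not depend on $A$ except through $C_0$, $d$ and $q$.
\end{lemma}

\begin{proof}
Write $F=F^A_{\theta,\theta'}$. Since $G$ is unimodular, we have
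\begin{gather}
|F|\leq\min\big(W(\theta')\|\theta\|_{L^1},\,W(\theta)\|\theta'\|_{L^1}\big),\label{e:bound}\\
F(sgs')=F^A_{\theta(\cdot\,s^{-1}),\,\theta'(\cdot\,s')}(g).\label{e:translate}
\end{gather}
Condition (1) follows, because $\theta$ and $\theta'$ are smooth and compactly supported.

For (2), unfolding the integral gives
\[ F(g^{-1}h)=\int_{\Gamma\backslash G}\ \sum_{\lambda,\lambda'\in\Gamma}\theta(\lambda\omega g)\,1_A(\lambda\lambda'^{-1})\,\theta'(\lambda'\omega h)\,d\omega . \]
As $\Gamma\backslash G$ has finite volume, it is enough to bound the Schatten norm of the integrand for a fixed $\omega$.

Fix finite families $(g_i)$, $(h_j)$ and unit vectors $\xi,\zeta$. Consider the finite matrix $K$ with rows indexed by pairs $(i,\lambda)$, columns indexed by pairs $(j,\lambda')$, and entries
\[ \xi_i|\theta(\lambda\omega g_i)|^{1/2}\cdot1_A(\lambda\lambda'^{-1})\cdot|\theta'(\lambda'\omega h_j)|^{1/2}\zeta_j . \]
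The condition $\lambda\lambda'^{-1}\in A$ means that $\lambda'^{-1}$ belongs to the translate $\lambda^{-1}A$. So the columns of the middle factor have at most $p_A(k)$ restrictions to any $k$ rows. Lemma \ref{l:chaining} gives
\[ \|K\|_q\leq C\,W(\theta)^{1/2}W(\theta')^{1/2}. \]

The matrix to be estimated has the form $VKV'$. Here the $i$-th row of $V$ is supported on the pairs $(i,\lambda)$, and its entries have modulus $|\theta(\lambda\omega g_i)|^{1/2}$. These rows have disjoint supports, so $\|V\|_\infty\leq W(\theta)^{1/2}$. Similarly $\|V'\|_\infty\leq W(\theta')^{1/2}$. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{t:uniform}}
Consider the bilinear form $(\theta,\theta')\mapsto L(F^A_{\theta,\theta'})$. By \eqref{e:bound}, it is $L^1$-continuous in each variable. By \eqref{e:translate} and Theorem \ref{t:limit}, it is invariant under right translations of each variable. Uniqueness of the Haar measure gives a number $c(A)$ such that
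\[ L(F^A_{\theta,\theta'})=c(A)\int\theta\int\theta' . \]
For $x,y\in\Gamma$, a change of variables shows that
\[ F^{xAy}_{\theta,\theta'}=F^A_{\theta(x\,\cdot),\,\theta'(y^{-1}\cdot)} . \]
Therefore $c(xAy)=c(A)$.

Fix $\theta\geq0$ with $\int\theta=1$, and put
\[ \nu_t(\gamma)=\int_G\theta(\omega)\,\theta(\gamma^{-1}\omega e^{t\rho})\,d\omega . \]
This is a finitely supported positive measure on $\Gamma$, and $\nu_t(A)=F^A_{\theta,\theta}(e^{t\rho})$.

All the sets $xAy$ have the same function $p_A$. So Lemma \ref{l:induced} gives the same constant $B$ for all of them, and Theorem \ref{t:limit} yields
\[ |\nu_t(xAy)-c(A)|\leq Ce^{-\eta t}\quad\text{for all }x,y\in\Gamma . \]
This applies in particular to $A=\Gamma$. The total mass $\nu_t(\Gamma)$ is the matrix coefficient at $e^{t\rho}$ of the function $\sum_\lambda\theta(\lambda\,\cdot)$ in $L^2(\Gamma\backslash G)$. By the Howe--Moore theorem, its limit is $c(\Gamma)=1/\mathrm{vol}(\Gamma\backslash G)>0$.

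Theorem \ref{t:uniform} follows with $\mu_t=\nu_t/\nu_t(\Gamma)$ for large $t$, and $\dens(A)=c(A)/c(\Gamma)$. \qed

\subsection{Proof of Corollary \ref{c:orders}}
The translate $xP$ is the set $\{\gamma:\gamma\geq x\}$. Since the order is directed and $\Gamma$ is non-trivial, $P\neq\{1\}$, so every finite set has a strict upper bound.

If $x$ is a lower bound of the support of $\mu_t$, then $\mu_t(xP)=1$. If $x$ is a strict upper bound, then $\mu_t(xP)=0$. So the conclusion of Theorem \ref{t:uniform} fails for $P$. \qed

\section{Sets and actions of small dimension}\label{s:classification}

\subsection{Proof of Theorem \ref{t:periodic}}
Choose $1\leq d<d'<n-1$ with $p_A(k)=O(k^d)$. Let $\mathcal B$ be the Boolean algebra generated by the left translates of $A$ and the periodic sets. It is countable, because $\Gamma$ is finitely generated.

Suppose that $B\in\mathcal B$ is built from $j$ translates of $A$ and the cosets of a normal subgroup $\Gamma'$ of finite index. Then $p_B(k)\leq[\Gamma:\Gamma']\,p_A(jk)$. So Theorem \ref{t:uniform} applies to all of $\mathcal B$, and $\dens$ is an invariant finitely additive probability on $\mathcal B$. It extends to an invariant Borel probability on the Stone space $\Omega$ of $\mathcal B$, in which $\Gamma$ is a dense orbit.

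\subsubsection{The system $(\Omega,\dens)$ is compact}
For $B\in\mathcal B$ and $y\in\Gamma$, we have
\[ \sum_\gamma\mu_t(\gamma)1_B(\gamma y)=\mu_t(By^{-1}), \]
and this converges to $\dens(B)$ uniformly in $y$. Hence the averages of any continuous function on $\Omega$ converge uniformly to a constant. So $\dens$ is the only invariant probability measure, and it is ergodic.

Since $p_B$ grows polynomially, the family $\{xB\}_{x\in\Gamma}$ has finite dual Vapnik--Chervonenkis dimension. It therefore has finite Vapnik--Chervonenkis dimension, and by the Sauer--Shelah lemma it has polynomially many traces on $k$ points. By Lemma \ref{l:packing}, the orbit of $1_B$ is precompact in $L^2(\Omega,\dens)$.

So the system has discrete spectrum. By Mackey's theorem \cite{Mackey}, it is measurably isomorphic to a homogeneous space $K/K_1$ with its invariant measure. Here $K$ is a compact metrizable group and $\Gamma$ acts through a homomorphism to $K$ with dense image. Let $\bar A\subset K/K_1$ be the measurable set corresponding to $A$.

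\subsubsection{A packing estimate}
For $z\in K/K_1$, put $c_z=\{g\in K:gz\in\bar A\}$. Define
\[ \delta(z,z')=\mathrm{Haar}(c_z\triangle c_{z'}). \]
This is a continuous $K$-invariant pseudo-metric on $K/K_1$.

Any $k$ translates of $\bar A$ by elements of $K$ define at most $p_A(k)$ cells of positive measure. Indeed, this holds for elements of $\Gamma$, and a cell of positive measure persists under small perturbations of the translating elements.

Suppose that $z_1,\dots,z_N$ are at mutual distance more than $\varepsilon$. This is an open condition, so we may take these points generic. By Fubini's theorem, for almost every $k$-tuple in $K$, each $z_i$ then lies in a cell of positive measure. So the sets $c_{z_i}$ have at most $p_A(k)$ traces on almost every $k$-tuple. Lemma \ref{l:packing} gives
\begin{equation}\label{e:pack}
N\leq C\varepsilon^{-d'} .
\end{equation}

\subsubsection{The identity component preserves $\bar A$}
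Let $Z$ be the metric space associated with $\delta$. We use the following consequence of Margulis' superrigidity and arithmeticity theorems \cite{Margulis}, see also \cite{BFH}. If $\Gamma$ has dense image in a compact Lie group, then the Lie algebra of that group is a sum of copies of $\mathfrak{su}(n)$. By the structure theory of compact groups, the identity component $K^\circ$ is therefore a quotient of a product of copies of $\SU(n)$.

Suppose that one of these copies has a non-trivial orbit $O\subset Z$. Then $O$ is a connected manifold on which a torus of dimension $n-1$ acts with finite kernel. So $\dim O\geq n-1$.

We claim that $\delta$ dominates a multiple of a Riemannian distance on $O$. Fix a small $r_0>0$. Let $z'=\exp(rV)z$, where $0<r\leq r_0$ and $V$ is a unit vector orthogonal to the Lie algebra of the stabilizer of $z$. Choose an integer $j$ with $r_0\leq jr\leq2r_0$. By compactness and invariance, there is $c_0>0$, independent of these choices, such that
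\[ c_0\leq\delta(z,\exp(jrV)z)\leq j\,\delta(z,z'). \]
Hence $\delta(z,z')\geq c_0r/2r_0$, which proves the claim.

It follows that $O$ contains at least $c\,\varepsilon^{-(n-1)}$ points at mutual distance more than $\varepsilon$. This contradicts \eqref{e:pack}. So $K^\circ$ acts trivially on $Z$. Since $K^\circ$ is normal in $K$, this means that $\bar A$ is $K^\circ$-invariant up to a null set.

\subsubsection{Conclusion}
The group $K/K^\circ$ is profinite. So $1_A$ is a limit in $L^2(\Omega,\dens)$ of functions each of which is invariant under a normal subgroup $\Gamma'\subset\Gamma$ of finite index.

By ergodicity, the space of $\Gamma'$-invariant functions has dimension at most $[\Gamma:\Gamma']$. The indicator functions of the cosets of $\Gamma'$ already span a space of this dimension. Thus $1_A$ is an $L^2$-limit of periodic functions. The sets where these functions exceed $\frac12$ are the required periodic sets. \qed

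\subsection{Proof of Theorem \ref{t:actions}}
Let $\cP$ be a partition of $M$ with $\cdim\cP<d(G)$, and let $E$ be a union of its pieces. For $y\in M$, put
\[ E_y=\{\gamma\in\Gamma:\gamma y\in E\}. \]
Then $xE_y=\{\gamma:\gamma y\in xE\}$, so $p_{E_y}\leq p_\cP$. We also have $E_yx=E_{x^{-1}y}$. The constants in the proof of Theorem \ref{t:uniform} depend only on the bound for $p_{E_y}$, so they do not depend on $y$.

\subsubsection{Unique ergodicity of orbit closures}
Let $\varphi\in C(M)$. It is a uniform limit of step functions on partitions as above. So the continuous functions $\sum_\gamma\mu_t(\gamma)\,\varphi\circ\gamma$ converge uniformly. Their limit has the form $y\mapsto\int\varphi\,d\nu_y$, where $\nu_y$ is a probability measure depending continuously on $y$ and supported on the orbit closure of $y$.

The left invariance of $\dens$ shows that $\nu_y$ is invariant. The right invariance shows that $\nu_{\gamma y}=\nu_y$. So $y\mapsto\nu_y$ is constant on each orbit closure. Integrating the averages against an invariant probability measure on that orbit closure, we find that this measure is $\nu_y$. This proves (1).

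\subsubsection{The connected case}
Assume the hypotheses of (2), and let $\nu$ be the unique invariant probability measure on $M$.

Let $\Gamma'\subset\Gamma$ be a normal subgroup of finite index. It is a lattice, so the previous paragraph applies to it and gives a continuous map $y\mapsto\nu'_y$. The space $M$ is a finite union of $\Gamma'$-orbit closures, so this map takes finitely many values. As $M$ is connected, it is constant. Hence $\nu$ is also the only $\Gamma'$-invariant probability measure.

Fix $y\in M$ and $x\in\Gamma$. Theorem \ref{t:uniform}, applied to the sets $E_y\cap x\Gamma'$, shows that the limit
\[ \varphi\longmapsto[\Gamma:\Gamma']\ \lim_{t\to\infty}\sum_{\gamma\in x\Gamma'}\mu_t(\gamma)\,\varphi(\gamma y) \]
exists for $\varphi\in C(M)$. It is a $\Gamma'$-invariant probability measure, so it is equal to $\nu$.

Suppose that $\nu$ is not a Dirac mass. Using a sufficiently fine partition, we find a set $E$ as above, continuous functions $\varphi_1\leq1_E\leq\varphi_2$, and $\varepsilon>0$ such that
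\[ \int\varphi_1\,d\nu>\varepsilon,\qquad\int\varphi_2\,d\nu<1-\varepsilon . \]
Then the relative density of $E_y$ in every coset of every such $\Gamma'$ lies between $\varepsilon$ and $1-\varepsilon$. So $\dens(E_y\triangle B)\geq\varepsilon$ for every periodic set $B$. This contradicts Theorem \ref{t:periodic}, and the proof is complete. \qed

\end{document}
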